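\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newenvironment{pf}{\noindent{\it Proof:}\quad}{\hfill Q.E.D.\medskip}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}
\title{Branched coverings of large degree of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed hyperbolic manifold of even dimension $n\ge4$. We show that the following branched coverings of $M$ are never hyperbolic:

a) cyclic coverings of degree at least $24$, branched along an arbitrary submanifold of codimension two, and

b) regular coverings branched along a totally geodesic submanifold of codimension two, with branching orders at least $24$.

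For these dimensions and degrees, this answers a question of Gromov and Thurston. The proof compares the Gauss--Bonnet formula with a strict form of the mapping degree inequality.
\end{abstract}

\section{Introduction}

Gromov and Thurston \cite{gt} constructed negatively curved manifolds as cyclic coverings $X\to M$ of a closed hyperbolic manifold $M$, branched along a totally geodesic submanifold $\Sigma$ of codimension two. In dimensions $2$ and $3$ such a covering is again hyperbolic. In dimensions $n\ge4$ they showed that, among the coverings of one of their pairs $(M,\Sigma)$, only finitely many can be hyperbolic. It is expected that none is. The following statement is part of a conjecture formulated by Hamenst\"adt \cite{ham}, which goes back to a question in \cite{gt}.

\medskip\noindent
{\bf Conjecture}: {\em A nontrivial finite covering of a closed hyperbolic manifold of dimension $n\ge4$, branched along a closed totally geodesic submanifold of codimension two, admits no metric of constant curvature.}
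\medskip

Earlier results need additional information on $(M,\Sigma)$. Fine and Premoselli \cite{fp} obtained non-hyperbolic coverings in dimension $4$ by constructing Einstein metrics on them, which requires a wide collar around $\Sigma$. Hamenst\"adt and J\"ackel \cite{hj} extended this construction to all dimensions. When $\Sigma$ lies in the mirror of a reflection of $M$ and bounds in it, Hamenst\"adt \cite{ham}, improving on \cite{hj}, proved that at most one of the cyclic coverings is hyperbolic. Her theorem does not say which degree might be exceptional.

We give a bound for the degree which depends neither on $M$, nor on $\Sigma$, nor on the even dimension. No collar and no symmetry is assumed, and for cyclic coverings $\Sigma$ need not be geodesic or $\pi_1$-injective.

\medskip\noindent
{\bf Theorem 5.2}: {\em Let $M$ be a closed hyperbolic manifold of even dimension $n\ge4$, and let $X\to M$ be a regular covering branched along a submanifold $\Sigma$ of codimension two, with all branching orders at least $24$. Assume that the covering is cyclic (definition 2.1), or that $\Sigma$ is totally geodesic. Then $X$ is not homotopy equivalent to a closed hyperbolic manifold.}
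\medskip

This is not the whole conjecture. We do not treat branching orders below $24$ or irregular coverings. In odd dimensions we only get an explicit bound for the degree in terms of $(M,\Sigma)$, see corollary 5.4.

\medskip\noindent
{\bf Loss of volume.} If $X$ were hyperbolic, its quotient by the deck group could be replaced by a hyperbolic orbifold $O$ mapping with degree one to $M$. The mapping degree inequality gives $\Vol(M)\le\Vol(O)$. Our main estimate says how far this is from an equality. It holds in even and odd dimensions. Put $m=n-1$, and define $r(d)>0$ by
$$\sinh r(d)=\frac{\sqrt{2/(3m)}}{\sin(\pi/d)}.$$

\noindent
{\bf Theorem 4.3}: {\em Let $n\ge4$, and let $O=\Lambda\backslash\Hy^n$ be a closed oriented orbifold whose singular locus consists of disjoint codimension two submanifolds $S_i$ of orders $d_i\ge24$. Every homomorphism $\rho$ from $\Lambda$ to the fundamental group of a closed oriented hyperbolic $n$-manifold satisfies}
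$$|\Vol(\rho)|\le\Vol(O)-\frac9{20}\sum_i\frac{2\pi}{m\,d_i}\bigl(\cosh^m r(d_i)-1\bigr)\Vol(S_i).$$

The loss per unit volume of $S_i$ grows like $d_i^{\,n-2}$. In even dimensions, the Gauss--Bonnet formula says that the loss is exactly $\frac{2\pi}{m}(1-1/d_i)$. These two statements are incompatible for $d_i\ge24$.

\medskip
The paper is organized as follows. Chapter 2 collects the facts we quote. In chapter 3 we show that the $S_i$ have disjoint collars of width $r(d_i)$. Two rotations with disjoint axes in $\Hy^n$ act on a common $\Hy^3$, so this reduces to J\o rgensen's inequality, used as in \cite{gm}. In chapter 4 we prove theorem 4.3 with the natural maps of Besson, Courtois and Gallot \cite{bcg,bcg2}. The new point is that $\rho$ kills the rotations, which forces the Jacobian of the natural map to be small throughout the collars. In chapter 5 we realize the deck group by isometries, as in \cite{gt,hj}, and prove theorem 5.2.

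Throughout, $n\ge4$ and $m=n-1$. The manifolds $M$ and $X$ are closed, connected and oriented.

\section{Preliminaries}

\subsection{Branched coverings and orbifolds}

\begin{df}
A regular branched covering is the quotient map $p:X\to M=X/G$ of a smooth, faithful, orientation preserving action of a finite group $G$ with the following property. The points with nontrivial stabilizer form a nonempty closed submanifold of codimension two, along each component of which the stabilizer is a constant cyclic group. The orders of these groups are the branching orders, and the image of the submanifold is the branch locus $\Sigma$. The covering is cyclic of degree $d$ if $G=\Z/d$ and all branching orders equal $d$.
\end{df}

If $M$ is hyperbolic and $\Sigma$ is totally geodesic, then the pulled back path metric on $X$ has cone angles larger than $2\pi$ and is locally CAT$(-1)$. Hence every finite group of isometries of $\widetilde X$ has a fixed point (\cite{bh}, II.2.8).

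\begin{df}
A cocompact lattice $\Lambda\subset \mathrm{Isom}^+(\Hy^n)$ is called rotational if it has torsion, and every nontrivial point stabilizer is a cyclic group of rotations about a totally geodesic subspace of codimension two. These subspaces are the axes of $\Lambda$. The order of an axis is the order of its rotation group.
\end{df}

Distinct axes are disjoint. They project to finitely many disjoint closed hyperbolic $(n-2)$-manifolds $S_i$ in the orbifold $O=\Lambda\backslash\Hy^n$. We denote their orders by $d_i$, and the underlying manifold of $O$ by $|O|$.

Let $\omega_k$ be the volume of the unit $k$-sphere. For even $k$, a closed hyperbolic $k$-manifold or $k$-orbifold has volume $(-1)^{k/2}\omega_k/2$ times its (orbifold) Euler characteristic. We have $\omega_n=2\pi\omega_{n-2}/m$ and
$$\chi(|O|)=\chi^{orb}(O)+\sum_i(1-1/d_i)\chi(S_i).$$
For even $n$ it follows that
\begin{equation}\label{gb}
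(-1)^{n/2}\,\frac{\omega_n}{2}\,\chi(|O|)=\Vol(O)-\frac{2\pi}{m}\sum_i\Bigl(1-\frac1{d_i}\Bigr)\Vol(S_i).
\end{equation}

\subsection{Volume of representations and barycenters}

Let $M=\Gamma\backslash\Hy^n$ be a hyperbolic manifold, $\Lambda\subset \mathrm{Isom}^+(\Hy^n)$ a cocompact lattice, and $\rho:\Lambda\to\Gamma$ a homomorphism. For a smooth $\rho$-equivariant map $F:\Hy^n\to\Hy^n$ put
$$\Vol(\rho)=\int_{\Lambda\backslash\Hy^n}\operatorname{Jac}F.$$
If $\Lambda_0\subset\Lambda$ is torsion-free of finite index, then $F$ induces a map $\Lambda_0\backslash\Hy^n\to M$, whose degree is $[\Lambda:\Lambda_0]\Vol(\rho)/\Vol(M)$. In particular $\Vol(\rho)$ does not depend on $F$.

Fix $o\in\Hy^n$. Let $B_\xi$ be the Busemann function of $\xi\in\partial\Hy^n$ with $B_\xi(o)=0$. Its Hessian is $I-\nabla B_\xi\otimes\nabla B_\xi$. We use two facts from \cite{bcg}, appendices A and B.

\begin{lem}\label{bcg}
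(i) If $\sigma$ is a probability measure on $\partial\Hy^n$ without atoms, then $y\mapsto\int B_\xi(y)\,d\sigma(\xi)$ is proper and strictly convex. Its minimum point, the barycenter of $\sigma$, depends equivariantly on $\sigma$.

(ii) If $H$ is a positive definite symmetric $n\times n$ matrix of trace one, $n\ge3$, then
$$\frac{\sqrt{\det H}}{\det(I-H)}\le\Bigl(\frac{\sqrt n}{n-1}\Bigr)^n.$$
\end{lem}

\subsection{Visual measures}

We work in the hyperboloid model, with Lorentzian product $\langle\cdot,\cdot\rangle$. Let $\nu_x$ be the visual probability measure of $x\in\Hy^n$. We identify a unit vector $u\in T_x\Hy^n$ with the ideal point represented by $x+u$, and write $\E$ for the uniform average over $u$. The density of $\nu_{x'}$ with respect to $\nu_x$ is the Poisson kernel
$$P_{x'}(u)=\bigl(-\langle x',x+u\rangle\bigr)^{-m}.$$
In particular $\E P_{x'}=1$.

\begin{lem}\label{mom}
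Let $x'=\cosh t\cdot x+\sinh t\cdot v$, with $v$ a unit vector in $T_x\Hy^n$ and $t>0$. Then

(i) $\E[uP_{x'}]=\mu v$ with $\mu\ge\frac mn\tanh t$,

(ii) $\E[P_{x'}^2]\le\exp\bigl(2m^2(\cosh t-1)/n\bigr)$.
\end{lem}

\begin{pf}
Write $C=\cosh t$ and $S=\sinh t$. Consider an ideal point whose direction at $x'$ has component $a$ along the geodesic from $x$ through $x'$. For this point,
$$\langle u,v\rangle=\frac{Ca+S}{C+Sa}=a+\frac{S(1-a^2)}{C+Sa},\qquad P_{x'}=(C+Sa)^m.$$
Under $\nu_{x'}$, the number $a$ is distributed like a coordinate on the unit sphere of $\mathbb R^n$. So its distribution is symmetric, and its moments are
$$\E a^{2k}=\frac{1\cdot3\cdots(2k-1)}{n(n+2)\cdots(n+2k-2)}\le\frac{(2k)!}{k!\,(2n)^k}.$$

(i) By symmetry $\E[uP_{x'}]$ is a multiple $\mu v$ of $v$. Since $(C+Sa)^{-1}+(C-Sa)^{-1}\ge2/C$, we get
$$\mu=\E\,\frac{S(1-a^2)}{C+Sa}\ge\frac SC\Bigl(1-\frac1n\Bigr).$$

(ii) We have $\E[P_{x'}^2]=\E(C+Sa)^m$. Expanding, and using $\binom m{2k}\le(m(m-1))^k/(2k)!$, gives
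$$\E(C+Sa)^m\le C^m\exp\Bigl(\frac{m(m-1)}{2n}\tanh^2t\Bigr).$$
Now use $C^m\le e^{m(C-1)}$, $\tanh^2t\le2(C-1)$ and $m+m(m-1)/n=2m^2/n$.
\end{pf}

\section{Collars around the axes}

J\o rgensen's inequality \cite{jor} says that, if $f,g\in SL_2\mathbb C$ generate a discrete non-elementary group, then
$$|\operatorname{tr}^2f-4|+|\operatorname{tr}[f,g]-2|\ge1.$$
If $f$ and $g$ have axes at complex distance $\delta+i\theta$, then (see \cite{gm})
$$4(\operatorname{tr}[f,g]-2)=(\operatorname{tr}^2f-4)(\operatorname{tr}^2g-4)\sinh^2(\delta+i\theta).$$

\begin{lem}\label{collar}
Let $A_1\ne A_2$ be axes of a rotational lattice $\Lambda$, of orders $d_1,d_2\ge24$. Then their distance $\delta$ is larger than $r(d_1)+r(d_2)$.
\end{lem}

\begin{pf}
The axes form a locally finite family of disjoint subspaces, and $\Lambda$ is cocompact. Hence $\delta>0$, and $A_1,A_2$ have a common perpendicular.

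Let $\zeta_j\in\Lambda$ be a rotation by $2\pi/d_j$ about $A_j$, and let $N_j\subset\mathbb R^{n,1}$ be the spacelike plane orthogonal to $A_j$. The tangent vectors of the common perpendicular at its two feet lie in $N_1$ and $N_2$ respectively, and they span a Lorentzian plane. So $N_1+N_2$ is contained in a subspace $V$ of signature $(3,1)$.

Both $\zeta_j$ preserve $V$ and act trivially on $V^\perp$. They therefore generate a discrete group of isometries of the $\Hy^3$ contained in $V$. There they are rotations of order greater than two about lines at distance $\delta>0$, so the group is non-elementary.

Put $\tau_j=\sin(\pi/d_j)$. Then $\tau_j^2<0.0171$ and $\operatorname{tr}^2\zeta_j-4=-4\tau_j^2$. Since $|\sinh(\delta+i\theta)|\le\cosh\delta$, J\o rgensen's inequality gives
$$4\tau_1^2+4\tau_1^2\tau_2^2\cosh^2\delta\ge1.$$
Hence
$$\tau_1\tau_2\cosh\delta\ge\tfrac12\sqrt{1-4\tau_1^2}>0.48.$$
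On the other hand, with $\beta=2/(3m)\le2/9$,
$$\tau_1\tau_2\cosh\bigl(r(d_1)+r(d_2)\bigr)=\sqrt{(\beta+\tau_1^2)(\beta+\tau_2^2)}+\beta<\tfrac49+0.0171<0.47.$$
\end{pf}

We call the $r(d)$-neighborhood of an axis of order $d$ its collar. In cylindrical coordinates the volume element is $\sinh r\cosh^{n-2}r\,dr\,d\theta\,dvol_A$. So, if all orders are at least $24$, the collars project to disjoint neighborhoods $T_i$ of the $S_i$, with
\begin{equation}\label{tube}
\Vol(T_i)=\frac{2\pi}{m\,d_i}\bigl(\cosh^mr(d_i)-1\bigr)\Vol(S_i).
\end{equation}

\begin{lem}\label{num}
For $d\ge24$ we have $\frac9{20}\bigl(\cosh^mr(d)-1\bigr)>d-1$.
\end{lem}

\begin{pf}
For $a>0$, the expression $(1+a/m)^{m/2}$ increases with $m$. Since $m\ge3$ and $\sin(\pi/d)\le\pi/d$, we get
$$\cosh^mr(d)-1\ge\Bigl(1+\frac{2d^2}{9\pi^2}\Bigr)^{3/2}-1.$$
For $d=24$ the right-hand side is $(1+128/\pi^2)^{3/2}-1>51.2$, and $\frac9{20}\cdot51.2=23.04$. The right-hand side is a convex function of $d^2$ vanishing at $0$. So for $d\ge24$,
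$$\tfrac9{20}\bigl(\cosh^mr(d)-1\bigr)>23\,(d/24)^2\ge d-1.$$
\end{pf}

\section{Loss of volume in the collars}

\subsection{An estimate on the visual sphere}

Let $A$ be an axis of order $d$, and let $x$ be a point at distance $r>0$ from $A$. Denote by $x_+$ and $x_-$ the images of $x$ under the rotations about $A$ by the angles $\pi/d$ and $-\pi/d$. Let $e\in T_x\Hy^n$ be the unit vector in the direction of positive rotation. Put
$$Q=P_{x_+}-P_{x_-},\qquad
\eta(x)=\sqrt n\;\inf_{\lambda\in\mathbb R}\bigl(\E(\langle u,e\rangle-\lambda Q)^2\bigr)^{1/2}.$$
Since $\E\langle u,e\rangle^2=1/n$, we have
\begin{equation}\label{eta}
1-\eta(x)^2=\frac{n\,\E[\langle u,e\rangle Q]^2}{\E[Q^2]}.
\end{equation}

\begin{lem}\label{sphere}
If $d\ge24$ and $0<r\le r(d)$, then $\eta(x)\le\frac{11}{20}$.
\end{lem}

\begin{pf}
Put
$$\alpha=\pi/d,\qquad b=\sinh r\sin\alpha,\qquad w=mb^2,\qquad \kappa=m/n,\qquad \ell=1.005.$$
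Then $0<w\le2/3$, $3/4\le\kappa<1$ and $2/(1+\cos\alpha)\le\ell$.

In the hyperboloid model $x_\pm=y\pm be$, where $y$ is orthogonal to $e$ and $\langle y,y\rangle=-(1+b^2)$. The number $c=\cosh d(x,x_\pm)$ satisfies
$$c-1=\sinh^2r\,(1-\cos\alpha)=\frac{b^2}{1+\cos\alpha}\le\frac{\ell w}{2m}.$$
In particular $c^2\le e^{2(c-1)}\le e^{\ell w/3}$.

The unit vector at $x$ pointing to $x_\pm$ has component $\pm b/\sqrt{c^2-1}$ along $e$. By lemma \ref{mom} (i),
$$\E[\langle u,e\rangle Q]\ge\frac{2mb}{nc},\qquad\text{hence}\qquad n\,\E[\langle u,e\rangle Q]^2\ge\frac{4\kappa w}{c^2}.$$
By lemma \ref{mom} (ii), $\E[P_{x_\pm}^2]\le e^{\ell\kappa w}$.

Let $\hat y=y/\sqrt{1+b^2}\in\Hy^n$. The inequality of arithmetic and geometric means gives $P_{x_+}P_{x_-}\ge(1+b^2)^{-m}P_{\hat y}^2$. As $\E[P_{\hat y}^2]\ge(\E P_{\hat y})^2=1$, we obtain $\E[P_{x_+}P_{x_-}]\ge e^{-w}$. Therefore
$$\E[Q^2]\le2\,(e^{\ell\kappa w}-e^{-w}).$$
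Inserting these bounds in (\ref{eta}) yields
$$1-\eta(x)^2\ge\frac2{\Phi(w,\kappa)},\qquad\text{where}\qquad
\Phi(w,\kappa)=e^{\ell w/3}\,\frac{e^{\ell\kappa w}-e^{-w}}{\kappa w}.$$

The two formulas
$$\Phi=\frac1\kappa\int_{-1}^{\ell\kappa}e^{(t+\ell/3)w}\,dt
=e^{\ell w/3}\Bigl(\int_0^\ell e^{t\kappa w}\,dt+\frac{1-e^{-w}}{\kappa w}\Bigr)$$
show that $\Phi$ is convex in each variable separately. So its maximum on $[0,2/3]\times[3/4,1]$ is attained at a corner. The values at the corners are
$$\Phi(0,\kappa)=\ell+1/\kappa<2.34,\qquad\Phi(\tfrac23,\tfrac34)=2.849\ldots,\qquad\Phi(\tfrac23,1)=2.702\ldots$$
Thus $\eta(x)^2\le1-2/2.86<0.3025=(11/20)^2$.
\end{pf}

\subsection{Natural maps}

Let $\Lambda$ be a rotational lattice whose axes all have order at least $24$. Let $M=\Gamma\backslash\Hy^n$ be a hyperbolic manifold, and $\rho:\Lambda\to\Gamma$ a homomorphism.

The lattice $\Lambda$ acts freely on the complement of its axes, which has full measure. Choose a Borel fundamental domain there, and define $f(\gamma z)=\rho(\gamma)o$ for $z$ in this domain and $\gamma\in\Lambda$. Then $f$ is measurable and $\rho$-equivariant. Since $\Gamma$ is torsion-free,
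\begin{equation}\label{inv}
f\circ\zeta=f\qquad\text{for every rotation }\zeta\in\Lambda.
\end{equation}

For $s>m$ let $k_x(z)=c_s\cosh^{-s}d(x,z)$, where the constant $c_s$ makes $k_x$ a probability density on $\Hy^n$. The probability measure
$$\sigma_x=\int_{\Hy^n}k_x(z)\,\nu_{f(z)}\,dz$$
on $\partial\Hy^n$ has a positive density with respect to $\nu_o$. Let $F_s(x)$ be its barycenter. The map $F_s$ is $\rho$-equivariant.

The derivatives of $k_x$ in $x$ are bounded by constant multiples of $k_x$. The derivatives of $B_\xi(y)$ in $y$ are bounded uniformly in $\xi$. So $\int B_\xi(y)\,d\sigma_x(\xi)$ is smooth in $(x,y)$. Its Hessian in $y$ is positive definite, and $F_s$ is smooth by the implicit function theorem.

\begin{lem}\label{jac}
We have $|\operatorname{Jac}F_s|\le(s/m)^n$ everywhere. If $x$ lies in the collar of an axis, but not on the axis, then
$$\limsup_{s\downarrow m}|\operatorname{Jac}F_s(x)|\le\eta(x).$$
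\end{lem}

\begin{pf}
Fix $x$, and write $\E_s$ and $\|\cdot\|_s$ for the mean and the $L^2$-norm with respect to $k_x(z)\,dz$. Define
$$U(\xi)=\nabla B_\xi(F_s(x)),\qquad H=\int U\otimes U\,d\sigma_x,\qquad\overline U(z)=\int U\,d\nu_{f(z)}.$$
Then $H$ is positive definite of trace one. By Jensen's inequality, $\E_s[\overline U\otimes\overline U]\le H$.

Let $u(z)$ be the unit vector at $x$ pointing to $z$, and let $T(z)=\tanh d(x,z)$. Under $\E_s$, the vector $u$ is uniformly distributed and independent of $T$. The derivative of $\log k_x(z)$ along a unit vector $v\in T_x\Hy^n$ is
$$L_v(z)=s\,T(z)\,\langle u(z),v\rangle,\qquad\text{so}\qquad\|L_v\|_s\le s/\sqrt n.$$
Differentiating the equation $\int\nabla B_\xi(F_s(x))\,d\sigma_x(\xi)=0$ gives
\begin{equation}\label{der}
(I-H)\,dF_s(v)=-\E_s[\overline U\,L_v].
\end{equation}
For any functions $h_1,\ldots,h_n$, the Cauchy--Schwarz inequality in the $n$-th exterior power of $L^2$ and Hadamard's inequality give
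\begin{equation}\label{cs}
\bigl|\det\bigl(\E_s[\overline Uh_1],\ldots,\E_s[\overline Uh_n]\bigr)\bigr|\le\sqrt{\det H}\;\prod_j\|h_j\|_s.
\end{equation}
Take $h_j=L_{e_j}$ for an orthonormal basis $e_1,\ldots,e_n$. Then (\ref{der}), (\ref{cs}) and lemma \ref{bcg} (ii) prove the first claim.

Now let $x$ lie in the collar of an axis of order $d$, and choose $e_1=e$. Let $\zeta\in\Lambda$ be the rotation by $2\pi/d$ about this axis, so that $\zeta x_-=x_+$. By (\ref{inv}) we have $\overline U\circ\zeta=\overline U$, and therefore
$$\int\overline U(z)\,k_{x_+}(z)\,dz=\int\overline U(z)\,k_{x_-}(z)\,dz.$$
In other words, $\E_s[\overline UQ_s]=0$ for the function $Q_s=(k_{x_+}-k_{x_-})/k_x$. So in (\ref{cs}) we may take $h_1=L_e-\lambda Q_s$, for any real $\lambda$, without changing the left-hand side. This gives
$$|\operatorname{Jac}F_s(x)|\le\Bigl(\frac sm\Bigr)^n\frac{\sqrt n}{s}\,\inf_\lambda\|L_e-\lambda Q_s\|_s.$$

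It remains to let $s$ decrease to $m$. We have
$$Q_s=\bigl(-\langle x_+,x+Tu\rangle\bigr)^{-s}-\bigl(-\langle x_-,x+Tu\rangle\bigr)^{-s},$$
which is a continuous function of $(s,T,u)\in[m,m+1]\times[0,1]\times S^{m}$. The distance $t=d(x,z)$ has density proportional to $\cosh^{-s}t\,\sinh^mt$, and the integral of this function tends to infinity as $s\downarrow m$. Hence $T\to1$ in probability. It follows that the Gram matrix of $(L_e,Q_s)$ converges to that of $(m\langle u,e\rangle,Q)$. Since $Q\ne0$, the last bound for $|\operatorname{Jac}F_s(x)|$ converges to $\eta(x)$.
\end{pf}

\begin{thm}\label{loss}
Let $n\ge4$, and let $\Lambda$ be a rotational lattice with all orders $d_i\ge24$. Put $O=\Lambda\backslash\Hy^n$. Every homomorphism $\rho$ from $\Lambda$ to the fundamental group of a closed oriented hyperbolic $n$-manifold satisfies
$$|\Vol(\rho)|\le\Vol(O)-\frac9{20}\sum_i\frac{2\pi}{m\,d_i}\bigl(\cosh^m r(d_i)-1\bigr)\Vol(S_i).$$
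If $n$ is even, then
$$|\Vol(\rho)|<(-1)^{n/2}\,\frac{\omega_n}2\,\chi(|O|).$$
\end{thm}

\begin{pf}
For every $s>m$ we have $|\Vol(\rho)|\le\int_O|\operatorname{Jac}F_s|$, and the integrands are uniformly bounded as $s\downarrow m$. By lemmas \ref{sphere} and \ref{jac}, their upper limit is at most $1$ everywhere, and at most $11/20$ almost everywhere on the disjoint sets $T_i$. Fatou's lemma and (\ref{tube}) give the first inequality.

There is at least one $S_i$. So lemma \ref{num} shows that the right-hand side of the first inequality is strictly smaller than the right-hand side of (\ref{gb}).
\end{pf}

\section{Hyperbolic branched coverings}

\subsection{The deck group as a group of isometries}

Let $p:X\to M=X/G$ be a regular branched covering. Put $\Pi=\pi_1X$, and let $\Lambda$ be the group of all lifts of elements of $G$ to $\widetilde X$. Then $\Pi$ is normal in $\Lambda$, with quotient $G$.

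\begin{lem}\label{real}
Assume that all branching orders are at least $24$. Assume also that $p$ is cyclic, or that $M$ is hyperbolic and $\Sigma$ is totally geodesic. If $X$ is homotopy equivalent to a closed hyperbolic manifold, then $\Lambda$ is isomorphic to a rotational lattice. The orders of its axes are the branching orders of $p$, and $\chi(|\Lambda\backslash\Hy^n|)=\chi(M)$.
\end{lem}

\begin{pf}
The manifold $\widetilde X$ is contractible, and $\Pi$ is a torsion-free cocompact lattice in $\mathrm{Isom}^+(\Hy^n)$. By Mostow rigidity, conjugation of $\Pi$ by an element of $\Lambda$ is induced by a unique isometry. This extends the action of $\Pi$ on $\Hy^n$ to an action of $\Lambda$. It preserves orientation, because $G$ acts trivially on $H_n(X)$. We compare the fixed sets of the two actions of $\Lambda$, on $\widetilde X$ and on $\Hy^n$.

Let $h\in\Lambda$ have prime order $q$. By Smith theory (\cite{bre}, chapter III), its fixed set $Z\subset\widetilde X$ is nonempty and $\mathbb F_q$-acyclic, hence connected. So $Z$ is one component of the preimage of $\Sigma$. All its points have the same cyclic stabilizer $C$, which contains $h$ and whose order is a branching order. The manifold $Z$ is orientable, since a generator of $C$ orients its normal bundle.

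Let $\Delta$ be the centralizer of $h$ in $\Pi$. It preserves $Z$. Conversely, an element of $\Pi$ which preserves $Z$ normalizes $C$. Its commutators with elements of $C$ then lie in $C\cap\Pi=1$. So $\Delta$ is the stabilizer of $Z$ in $\Pi$, and it centralizes $C$. In particular $\Delta$ acts freely and cocompactly on $Z$.

The fixed set $A$ of $h$ in $\Hy^n$ is a nonempty totally geodesic subspace. The fixed sets of the elements of the coset $h\Pi$ form a locally finite $\Pi$-invariant family. They are pairwise disjoint, because $\Pi$ acts freely. Hence the stabilizer of $A$ in $\Pi$ acts cocompactly on $A$. This stabilizer is $\Delta$: if $\gamma\in\Pi$ preserves $A$, then $\gamma h\gamma^{-1}\in h\Pi$ has the same fixed set as $h$, so it equals $h$.

Let $\Delta'\subset\Delta$ be a subgroup of finite index preserving the orientations of $Z$ and $A$. Both spaces are $\mathbb F_q$-acyclic, so
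$$H_*(\Delta'\backslash Z;\mathbb F_q)=H_*(\Delta';\mathbb F_q)=H_*(\Delta'\backslash A;\mathbb F_q).$$
Both quotients are closed orientable manifolds. It follows that $\dim A=\dim Z=n-2$.

In particular, no element of prime order acts trivially on $\Hy^n$. The kernel of the action is finite, so it is trivial, and $\Lambda$ is a cocompact lattice.

The group $C$ commutes with $h$, so it preserves $A$. It also commutes with the cocompact lattice $\Delta$ of $A\cong\Hy^{n-2}$, and $n-2\ge2$. Therefore $C$ fixes $A$ pointwise, and is a group of rotations about $A$.

Now let $K\subset\Lambda$ be a nontrivial stabilizer of a point of $\Hy^n$, and choose $h\in K$ of prime order. The point lies on the corresponding subspace $A$, so $C\subset K$. We claim that $K=C$. If $p$ is cyclic of degree $d$, then $K$ embeds in $\Lambda/\Pi=\Z/d$ and $|C|=d$, which gives the claim. If $\Sigma$ is totally geodesic, then $K$ fixes a point of the CAT$(-1)$ space $\widetilde X$. This point lies in $Z$, so again $K=C$.

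Every stabilizer $C$ of a point over $\Sigma$ contains an element of prime order. We conclude that $\Lambda$ is rotational, and that its axes correspond equivariantly to the components of the preimage of $\Sigma$, with the same groups $C$.

Finally, $M$ and $|\Lambda\backslash\Hy^n|$ are the quotients by $G$ of the aspherical manifolds $X$ and $\Pi\backslash\Hy^n$. In both cases $G$ acts on $H_*(\Pi;\mathbb Q)$ by conjugation in $\Lambda$. So both quotients have rational homology $H_*(\Pi;\mathbb Q)^G$.
\end{pf}

\subsection{Non-existence of hyperbolic metrics}

\begin{thm}\label{main}
Let $M$ be a closed hyperbolic manifold of even dimension $n\ge4$, and let $X\to M$ be a regular covering branched along a submanifold $\Sigma$ of codimension two, with all branching orders at least $24$. Assume that the covering is cyclic, or that $\Sigma$ is totally geodesic. Then $X$ is not homotopy equivalent to a closed hyperbolic manifold.
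\end{thm}

\begin{pf}
Suppose that it is. Realize $\Lambda$ as a rotational lattice by lemma \ref{real}, and put $O=\Lambda\backslash\Hy^n$.

The composition $\widetilde X\to X\to M$ is $\Lambda$-invariant. Its lift $\widetilde X\to\widetilde M$ is therefore equivariant with respect to a homomorphism $\rho:\Lambda\to\pi_1M$, which restricts to $p_*$ on $\Pi$. Since $p$ has degree $|G|=[\Lambda:\Pi]$, section 2.2 gives $|\Vol(\rho)|=\Vol(M)$. By theorem \ref{loss} and lemma \ref{real},
$$\Vol(M)<(-1)^{n/2}\,\frac{\omega_n}2\,\chi(|O|)=(-1)^{n/2}\,\frac{\omega_n}2\,\chi(M).$$
But the right-hand side equals $\Vol(M)$, by the Gauss--Bonnet formula.
\end{pf}

The argument also applies to orbifolds which are not presented by a covering.

\begin{cor}
Let $O$ be a closed oriented hyperbolic orbifold of even dimension $n\ge4$, whose singular locus is a nonempty submanifold of codimension two with all orders at least $24$. Then $|O|$ is not homotopy equivalent to a closed hyperbolic manifold.
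\end{cor}

\begin{pf}
A homotopy equivalence $|O|\to M$ would give a homomorphism $\rho$ with $|\Vol(\rho)|=\Vol(M)$, and we would have $\chi(|O|)=\chi(M)$. This contradicts theorem \ref{loss}, as before.
\end{pf}

In odd dimensions there is no substitute for (\ref{gb}) in our argument. What remains is an effective form of the finiteness theorem of \cite{gt}. Let $V_n$ be the volume of the regular ideal $n$-simplex.

\begin{cor}
Let $n\ge5$, and let $\Sigma$ be a totally geodesic codimension two submanifold of a closed hyperbolic $n$-manifold $M$. Suppose that $\Sigma$ is a subcomplex of a triangulation of $M$ with $N$ simplices of dimension $n$. If a cyclic covering of degree $d\ge24$ branched along $\Sigma$ is hyperbolic, then
$$\frac{9\pi}{10\,m\,d}\Bigl(\Bigl(1+\frac{2d^2}{3m\pi^2}\Bigr)^{m/2}-1\Bigr)\le\frac{V_nN-\Vol(M)}{\Vol(\Sigma)}.$$
\end{cor}

\begin{pf}
Let $O$ and $\rho$ be as in the proof of theorem \ref{main}. The triangulation lifts to one of $X$ with $dN$ simplices of dimension $n$. The Gromov--Thurston formula $\Vol(X)=V_n\|X\|$ for the simplicial volume (\cite{gro}) gives $\Vol(O)=\Vol(X)/d\le V_nN$.

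In the proof of lemma \ref{real}, the fixed set $Z$ is now convex, hence simply connected. So corresponding components of $\Sigma$ and of the singular locus of $O$ have the same fundamental group, namely the normalizer of $C$ in $\Lambda$ modulo $C$. Since $n-2\ge3$, they have the same volume by Mostow rigidity. The claim follows from the first inequality of theorem \ref{loss} and $\sin(\pi/d)\le\pi/d$.
\end{pf}

\begin{thebibliography}{99}
\bibitem{bcg} G.~Besson, G.~Courtois, S.~Gallot, {\em Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.
\bibitem{bcg2} G.~Besson, G.~Courtois, S.~Gallot, {\em In\'egalit\'es de Milnor--Wood g\'eom\'etriques}, Comment. Math. Helv. 82 (2007), 753--803.
\bibitem{bre} G.~Bredon, {\em Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem{bh} M.~Bridson, A.~Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.
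\bibitem{fp} J.~Fine, B.~Premoselli, {\em Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020), 991--1038.
\bibitem{gm} F.~Gehring, G.~Martin, {\em Commutators, collars and the geometry of M\"obius groups}, J. Anal. Math. 63 (1994), 175--219.
\bibitem{gro} M.~Gromov, {\em Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.
\bibitem{gt} M.~Gromov, W.~Thurston, {\em Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987), 1--12.
\bibitem{ham} U.~Hamenst\"adt, {\em The geometry of branched coverings of hyperbolic manifolds}, arXiv:2605.01027.
\bibitem{hj} U.~Hamenst\"adt, F.~J\"ackel, {\em Negatively curved Einstein metrics on Gromov--Thurston manifolds}, preprint, 2024.
\bibitem{jor} T.~J\o rgensen, {\em On discrete groups of M\"obius transformations}, Amer. J. Math. 98 (1976), 739--749.
\end{thebibliography}

\end{document}
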